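\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ind}{\mathbf{1}}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
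\numberwithin{equation}{section}

\begin{document}

\title{Cohen--Lenstra universality for the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider discrete Schr\"odinger operators on large cubes in $\Z^d$, $d\ge 2$, with independent integer potentials, for example Bernoulli ones. We prove that the Sylow subgroups of their cokernels have the same limiting law as those of dense random symmetric matrices. The disorder may be very dilute, and in the plane the density that we require is optimal up to a power of the logarithm.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Outline of the main results}

Cokernels of random integer matrices serve as models for class groups in number theory (see \cite{CL, W2}), for homology in topology (see \cite{DT}), and for sandpile groups in combinatorics (see \cite{CKLPW, W1}). Like local eigenvalue statistics, their limiting laws tend to depend on the symmetry class of the matrix and on little else.

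For symmetric matrices the basic result is due to Wood. Given a finite set of primes $\cP$, write $X_{\cP}=X\otimes\prod_{p\in\cP}\Z_p$; for a finite abelian group $X$ this is the product of its Sylow $p$-subgroups over $p \in \cP$. By a \emph{$\cP$-group} we mean a finite abelian group $G$ with $G_{\cP}=G$, and for such a group we put
\[
\mu_{\cP}(G)=\frac{\#\{\text{perfect symmetric pairings } G\times G\to\C^*\}}{|G|\,|\Aut G|}\prod_{p\in\cP}\prod_{k\ge0}\left(1-p^{-2k-1}\right).
\]

\begin{theorem}[Wood, \cite{W1}]\label{t:Wood}
Let $M_n$ be a random symmetric $n\times n$ integer matrix whose entries on and above the diagonal are independent copies of a random variable that is not constant modulo any prime. Then $\p[\cok(M_n)_{\cP}\cong G]\to\mu_{\cP}(G)$ for every $\cP$-group $G$.
\end{theorem}

It is a general open problem to find how far this universality extends to matrices with structure and with many deterministic entries (see the survey \cite{W2}). In spectral theory the standard test case for such an extension is the Anderson model. This leads to the following questions.
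\begin{itemize}
\item Does the law $\mu_{\cP}$ persist if only the diagonal is random, and the rest of the matrix is the nearest-neighbour hopping on a cube in $\Z^d$?
\item If it does, how much disorder is needed?
\end{itemize}

In dimension one the answer to the first question is negative, because the cokernel is always cyclic. We show that it is positive in all other dimensions (precise and more general statements are given in Section~\ref{sec:results}):

\begin{theorem}\label{t:intro1}
Let $d\ge2$, and let $H_L$ be the Schr\"odinger operator on $\{1,\dots,L\}^d$ with an i.i.d.\ integer potential that is not constant modulo any $p\in\cP$. Then $\p[\cok(H_L)_{\cP}\cong G]\to\mu_{\cP}(G)$ for every $\cP$-group $G$.
\end{theorem}

\begin{theorem}\label{t:intro2}
The same holds for the Bernoulli potential that equals $1$ with probability $\alpha_L\le 1/2$ and $0$ otherwise, provided that $\alpha_L\ge(\log L)^{10}/L$. For $d=2$ it fails if $\alpha_L\le 1/(2L)$.
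\end{theorem}

Earlier results on sparse matrices need either an expanding graph or growing degrees. M\'esz\'aros treated random regular graphs \cite{M1}. He also showed that one-dimensional non-symmetric band matrices with Haar distributed $p$-adic entries are universal exactly when the band width exceeds $\log_p n$ by a quantity tending to infinity \cite{M2}. Matrices with prescribed zero entries were studied by Kang, Lee and Yu \cite{KLY}. We do not know of an earlier result for a fixed Euclidean lattice.

The works closest to ours in method are those of Dunfield and Thurston on random Heegaard splittings \cite{DT} and of Bary-Soroker, Garzoni and Sodin on tridiagonal matrices \cite{BGS}. Both rest on the equidistribution of a long random product in a finite symplectic group. We also use symplectic transfer matrices, but on a cube they cannot equidistribute. Indeed, for a Bernoulli potential their product takes at most $2^{L^d}$ values, whereas the group $\Sp(2L^{d-1},\Z/p)$ has at least $p^{2L^{2d-2}}$ elements.

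\subsection{Applications}\label{ss:applications}

Join the boundary of the cube to a sink, as in the abelian sandpile model, and add $\xi_x$ further edges from each site $x$ to the sink. The sandpile group of the resulting graph is the cokernel of the Schr\"odinger operator with potential $2d+\xi_x$. Without additional edges this group is far from generic: for the $L\times L$ square it needs $L$ generators \cite{DRSV}. By Theorem~\ref{t:main} below, about $L(\log L)^{10}$ edges placed at random in the square already give each Sylow subgroup the limiting law known for dense Erd\H{o}s--R\'enyi graphs.

Taking $G$ trivial, we find the probability that $H_L$ is invertible modulo $p$. For $p=2$ it tends to $0.4194\ldots$ This is the limiting probability that every position is solvable in the game Lights Out on a square board, if each button toggles its neighbours and is wired to toggle itself with probability $1/2$. We also obtain that $\det H_L\ne0$ with probability tending to one (Corollary~\ref{c:det}).

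It is instructive to compare this with the real spectrum. The Anderson--Bernoulli model is localized near the spectral edge in every dimension $d \ge 2$ (see \cite{DS, LZ, LLZ}), and random matrix statistics are not expected there. At a finite prime, our results give random matrix statistics for the cokernel of $H_L-E$ at every integer energy $E$, already in the plane. We make no claim about real eigenvalue statistics. Nor do we treat events that involve all primes at once, such as cyclicity of the whole cokernel.

Section~\ref{sec:results} contains the statements and reduces them to a moment estimate. That estimate is proved in Section~\ref{sec:proof}, except for two algebraic lemmata that are deferred to Appendix~\ref{appendix}.

\section{Main results}\label{sec:results}

Let $\Gamma$ be a finite simple graph with $W$ vertices and adjacency matrix $A$, and let $\Lambda=\Gamma\times\{1,\dots,L\}$. For a potential $V\colon\Lambda\to\Z$ define a symmetric integer matrix $H$ by
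\begin{equation}\label{e:H}
(H\psi)(x,t)=V_{x,t}\,\psi(x,t)-\sum_{y\sim x}\psi(y,t)-\psi(x,t-1)-\psi(x,t+1),
\end{equation}
where $\psi(\cdot,0)=\psi(\cdot,L+1)=0$. Its cokernel is $\cok H=\Z^\Lambda/H\Z^\Lambda$. If $\Gamma$ is the grid $\{1,\dots,L\}^{d-1}$, then $\Lambda$ is a cube and we write $H_L$ for $H$.

\begin{definition}
A random integer $\xi$ is \emph{$(\cP,\alpha)$-balanced}, where $0<\alpha<1$, if
\[
\p[\xi\equiv j \bmod p]\le1-\alpha\quad\text{for all $p\in\cP$ and $j\in\Z$.}
\]
\end{definition}

\begin{theorem}\label{t:main}
Fix $d\ge2$ and a finite set of primes $\cP$. For every $L$ let the values of the potential of $H_L$ be independent and $(\cP,\alpha_L)$-balanced, and assume that
\[
\frac{\alpha_L L}{(\log L)^9}\to\infty .
\]
Then for every $\cP$-group $G$
\[
\lim_{L\to\infty}\p[\cok(H_L)_{\cP}\cong G]=\mu_{\cP}(G).
\]
\end{theorem}

The prime $2$ is allowed. The values of the potential need not be identically distributed, so an arbitrary deterministic integer background may be added. We deduce Theorem~\ref{t:main} from an estimate for the expected number of surjections onto a given group, which also covers slabs of polylogarithmic thickness. Below $\wedge^2G$ denotes the quotient of $G\otimes G$ by the subgroup generated by the elements $c\otimes c$.

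\begin{theorem}\label{t:moments}
For every $\cP$-group $G$ and every $\Delta$ there are constants $C,c>0$ with the following property. Assume that:
\begin{itemize}
\item \textbf{(geometry)} $\Gamma$ has degrees at most $\Delta$, a Hamiltonian path, and a vertex of odd degree.
\item \textbf{(disorder)} The variables $V_{x,t}$ are independent and $(\cP,\alpha)$-balanced.
\item \textbf{(size)} $W\ge C$ and $\alpha L\ge C(\log W)^9$.
\end{itemize}
Then
\begin{equation}\label{e:moments}
\Bigl|\,\E\,\#\Sur(\cok H,G)-|\wedge^2G|\,\Bigr|\le Ce^{-cW}+C\exp\left(-\frac{c\,\alpha L}{(\log W)^5}\right).
\end{equation}
\end{theorem}

These moments determine the limiting law:

\begin{proposition}[Wood, {\cite[Theorem 8.3 and Corollary 9.2]{W1}}]\label{p:Wood}
Let $X_n$ be random finitely generated abelian groups such that $\E\,\#\Sur(X_n,G)\to|\wedge^2G|$ for every $\cP$-group $G$. Then $\p[(X_n)_{\cP}\cong G]\to\mu_{\cP}(G)$ for every $\cP$-group $G$.
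\end{proposition}

\begin{remark}
For $L\ge3$ the grid $\{1,\dots,L\}^{d-1}$ has a Hamiltonian path (a snake), and its vertex $(1,2,\dots,2)$ has degree $2d-3$. Hence Theorem~\ref{t:main} follows from Theorem~\ref{t:moments} and Proposition~\ref{p:Wood}. It contains Theorem~\ref{t:intro1} and the positive part of Theorem~\ref{t:intro2}.
\end{remark}

\begin{remark}
For the negative part of Theorem~\ref{t:intro2}, let $d=2$. The operator with $V=0$ has eigenvalues $-2\cos\frac{j\pi}{L+1}-2\cos\frac{k\pi}{L+1}$, $1\le j,k\le L$, so its kernel has dimension $L$. If $\alpha_L\le1/(2L)$, then with probability tending to one fewer than $L$ diagonal entries are non-zero. In that case $H_L$ is singular and $\cok(H_L)_{\cP}$ is infinite for every non-empty $\cP$.
\end{remark}

\begin{corollary}\label{c:det}
Under the assumptions of Theorem~\ref{t:main}, for every $p\in\cP$
\[
\p[p\nmid\det H_L]\to\prod_{k\ge0}\left(1-p^{-2k-1}\right)\qquad\text{and}\qquad\p[\det H_L=0]\to0.
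\]
\end{corollary}

Indeed, the first limit is Theorem~\ref{t:main} for the set $\{p\}$ and the trivial group. If $\det H_L=0$, then $\cok H_L$ has at least $p^k/2$ surjections onto $\Z/p^k$. So \eqref{e:moments} gives $\limsup\p[\det H_L=0]\le2p^{-k}$ for every $k$.

\section{Moments of the cokernel}\label{sec:proof}

\subsection{Outline of the proof}\label{ss:plan}

We now prove Theorem~\ref{t:moments}. Fix $G\ne0$ and let $a$ be its exponent. The letters $C,c$ stand for positive constants that depend only on $G$ and $\Delta$ and may change from line to line.

Homomorphisms $\cok H\to G$ correspond to functions $\psi\colon\Lambda\to G$ with $H\psi=0$. Let $\rho_t(v)$ be the probability that $v$ is the Cauchy datum, after $t$ layers, of a $G$-valued solution that vanishes at $t=0$. The expected number of homomorphisms is the scalar product of two such functions, one coming from each end of $\Lambda$. We control them through the energy
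\[
\En(\rho_t)=\|\rho_t\|^2=\sum_v\rho_t(v)^2,
\]
which initially equals $|G|^W$. With $b$ of order $\log W$, we establish three properties.

\begin{enumerate}[label=(\roman*)]
\item\label{i} The component of $\rho_t$ that is invariant under local symplectic transformations away from a few defects is bounded in terms of $b$ and the number of defects (Lemma~\ref{l:apriori}).
\item\label{ii} As long as $\log\En(\rho_t)\ge Cb^2$, three more layers multiply $\log\En(\rho_t)$ by at most $1-c\alpha b^{-8}$ (Proposition~\ref{p:contr}).
\item\label{iii} On the orthogonal complement of an explicit space of invariant functions, three layers multiply the energy by at most $1-c\alpha b^{-5}$ (Proposition~\ref{p:gap}).
\end{enumerate}

The spectral gap \ref{iii} alone would need more than $W$ layers, and a cube does not have that many. The point of \ref{ii} is that it contracts the \emph{logarithm} of the energy. By \ref{i}, a large energy forces many defects, and distant defects dissipate energy simultaneously. Property \ref{i} holds because the Cauchy data of solutions form a Lagrangian subgroup.

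The scheme of averaging an $L^2$ energy down to a threshold, where a failure to contract would force almost invariance, is used for stationary measures by Gorodetski, Kleptsyn and Monakov \cite{GKM} and by Monakov \cite{Mo}. Products of two layers of local projections, expanded in almost orthogonal product vectors, are a standard tool for spin chains and random quantum circuits; see \cite{N, AALV, BHH}, and \cite{SHH} for blocks of logarithmic size.

The steps are arranged as follows:
\begin{itemize}
\item Section~\ref{ss:transfer} introduces the transfer matrices and the averaging operator.
\item Section~\ref{ss:local} describes the locally invariant functions.
\item Section~\ref{ss:apriori} proves \ref{i}.
\item Section~\ref{ss:loss} bounds the loss of energy in terms of the number of defects.
\item Sections~\ref{ss:contr} and~\ref{ss:gap} prove \ref{ii} and \ref{iii}, and Section~\ref{ss:final} concludes.
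\end{itemize}

\subsection{Transfer matrices and the operator $T$}\label{ss:transfer}

Let $X=(G^2)^\Gamma$, and write its elements as $v=(q,r)$ with $q,r\in G^\Gamma$. For an integer vector $u=(m,n)\in(\Z^2)^\Gamma$ put
\[
[u,v]=\sum_{x \in \Gamma}(m_xr_x-n_xq_x),\qquad\tau_uv=v+[u,v]\,u.
\]
The same formulae, applied to integer vectors $v$, define a symplectic form and the transvections $\tau_u$. These generate the group $\Sp=\Sp(2W,\Z)$, which acts on $X$, and
\begin{equation}\label{e:conj}
g\tau_ug^{-1}=\tau_{gu}\qquad (g\in\Sp).
\end{equation}
Let $e_x$ and $e_x'$ be the vectors equal to $(1,0)$ and $(0,1)$ at the site $x$ and to zero elsewhere. Then $\tau_{e_x}$ adds $r_x$ to $q_x$, and $\tau_{e'_x}$ subtracts $q_x$ from $r_x$. Together they generate the copy of $\SL(2,\Z)$ acting at $x$.

We let $\Sp$ act unitarily on $\ell^2(X)=\bigotimes_{x}\ell^2(G^2)$, taken with the counting measure, by $(gf)(v)=f(g^{-1}v)$. An operator on some of the tensor factors is extended by the identity on the others.

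Write $\psi_t=\psi(\cdot,t)$ and $V_t=\operatorname{diag}(V_{x,t})$. The equation $H\psi=0$ on the layer $t$ reads $(\psi_{t+1},\psi_t)=g_t(\psi_t,\psi_{t-1})$, where
\[
g_t(q,r)=((V_t-A)q-r,\;q).
\]
Hence, with $Y_0=\{r=0\}$ and $Y_1=\{q=0\}$,
\begin{equation}\label{e:hom}
\#\Hom(\cok H,G)=|g_L\cdots g_1Y_0\cap Y_1|.
\end{equation}

\begin{definition}
A function on $X$ is \emph{Lagrangian} if it is a convex combination of indicators $\Ind_{gY_0}$, $g\in\Sp$. In particular, the function
\[
\rho_t=\E\,\Ind_{g_t\cdots g_1Y_0}
\]
is Lagrangian.
\end{definition}

Let $J\in\Sp$ be the free transfer matrix, $J(q,r)=(-Aq-r,q)$. Then
\[
g_t=J\prod_x\tau_{e'_x}^{V_{x,t}}=\Bigl(\prod_x\tau_{e_x}^{V_{x,t}}\Bigr)J .
\]
Put $h_x=J^{-1}e'_x=e_x-\sum_{y\sim x}e'_y$. By \eqref{e:conj} and independence,
\begin{equation}\label{e:three}
\rho_{t+3}=J^2\,T\,J\rho_t,\qquad T=\prod_xD_{3,x}\prod_xD_{2,x}\prod_xD_{1,x},
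\end{equation}
where
\[
D_{1,x}=\E\,\tau_{e_x}^{V_{x,t+1}},\qquad D_{2,x}=\E\,\tau_{e'_x}^{V_{x,t+2}},\qquad D_{3,x}=\E\,\tau_{h_x}^{V_{x,t+3}} .
\]
These are contractions of $\ell^2(X)$, and within each of the three products they commute. The operator $T$ depends on $t$, but our bounds will not.

\subsection{Locally invariant functions}\label{ss:local}

Number the vertices of $\Gamma$ by $1,\dots,W$ along a Hamiltonian path. An \emph{interval} is a set of consecutive vertices.

\begin{definition}
For an interval $B$ let $\Sigma_B$ consist of the transvections $\tau_{e_x},\tau_{e'_x}$ with $x\in B$, and $\tau_{e_{x-1}+e_x+e_{x+1}}$ with $x-1,x,x+1\in B$. Let $K_B$ be the group generated by $\Sigma_B$, let $\Pi_B$ be the orthogonal projection onto the $K_B$-invariant functions, and put
\[
\cD_B(f)=\sum_{\sigma\in\Sigma_B}\|\sigma f-f\|^2 .
\]
\end{definition}

Call an integer vector \emph{full on $S\subset\Gamma$} if it vanishes outside $S$ and its component at each site of $S$ is a primitive vector of $\Z^2$. Thus $h_x$ is full on the set formed by $x$ and its neighbours. The next lemma expresses the generators of $K_B$ through the transvections that occur in $T$.

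\begin{lemma}\label{l:star}
Let $u$ be full on $S$, and let $x,y,z\in S$ be distinct. Then $\tau_{e_x+e_y+e_z}$ lies in the group generated by $\tau_u$ and by $\tau_{e_w},\tau_{e'_w}$, $w\in S$.
\end{lemma}

We use triples of sites rather than pairs because of a conservation law modulo~$2$, of a kind familiar for groups generated by transvections \cite{J}. For $w\in((\Z/2)^2)^B$ let $Q(w)\in\Z/2$ be the parity of the number of sites where $w$ does not vanish. Since $Q(q,r)=\sum_x(q_x+r_x+q_xr_x)$, this is a quadratic form whose polar form is $[\cdot,\cdot]$. For an integer vector $u$ we write $Q(u)$ for $Q(u\bmod2)$. It follows that
\begin{equation}\label{e:Q}
Q(\tau_uw)=Q(w)+(Q(u)+1)[u,w].
\end{equation}

\begin{definition}
Let $\cS$ be the set of triples $s=(F,\chi,\eps)$, where $F$ is a subgroup of $G$, $\chi$ is a character of $\wedge^2F$, and $\eps\in\Hom(F,\Z/2)$. Let $\cS_0$ be the subset where $\eps=0$. Define a unit vector $\phi_s\in\ell^2(G^2)$, supported on $F^2$, by
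\[
\phi_s(q,r)=|F|^{-1}\,\chi(q\wedge r)\,(-1)^{Q(\eps q,\eps r)}\qquad(q,r\in F),
\]
and put $\Phi_s^B=\bigotimes_{x\in B}\phi_s$. More generally, we call a vector $\bigotimes_{x\in B}\phi_{s(x)}$ \emph{elementary}.
\end{definition}

Every transvection preserves $(F^2)^B$. It also preserves $\sum_xq_x\wedge r_x\in\wedge^2F$, because it changes this sum by $[u,v]\wedge[u,v]=0$. Together with \eqref{e:Q} this shows that each $\Phi_s^B$ is $K_B$-invariant, and that $\Phi_s^\Gamma$ is $\Sp$-invariant for $s\in\cS_0$.

The function $\phi_s$ determines $F$, then $\eps$ (set $r=0$), and then $\chi$. Since $\phi_s(0,0)>0$, no two of these functions are proportional. So there is $\theta=\theta(G)\in(0,1)$ such that
\begin{equation}\label{e:overlap}
|\langle\Phi_s^B,\Phi_{s'}^B\rangle|\le\theta^{|B|}\qquad(s\ne s').
\end{equation}

\begin{lemma}\label{l:orbits}
There is $b_0=b_0(G)$ such that, for every interval with $|B|\ge b_0$, the vectors $\Phi_s^B$, $s\in\cS$, form a basis of the $K_B$-invariant functions on $(G^2)^B$.
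\end{lemma}

Lemmata~\ref{l:star} and~\ref{l:orbits} are proved in Appendix~\ref{appendix}.

Next we glue local projections together. Put $b(m)=\lceil2\log m/\log(1/\theta)\rceil$. Let $B$ be an interval of large length $m$. Cut it into consecutive \emph{cells} $C_0,\dots,C_N$, with lengths between $b(m)$ and $2b(m)$, and call the intervals $B_i=C_{i-1}\cup C_i$ \emph{blocks}. Blocks with indices of the same parity are disjoint, so their projections commute. For $I\subset\{1,\dots,N\}$ set
\[
M_I=\prod_{i\in I\text{ odd}}\Pi_{B_i}\prod_{i\in I\text{ even}}\Pi_{B_i},\qquad M=M_{\{1,\dots,N\}}.
\]
We write $|\Psi\rangle\langle\Psi'|$ for rank one operators.

\begin{lemma}\label{l:glue}
Let $m\ge C$, let $I$ be a non-empty set of consecutive indices, and let $U=\bigcup_{i\in I}B_i$. Then on $\ell^2((G^2)^U)$
\begin{equation}\label{e:glue}
M_I=\sum_{s\in\cS}|\Phi_s^U\rangle\langle\Phi_s^U|+\sum_jc_j|\Psi_j\rangle\langle\Psi_j'|,\qquad\sum_j|c_j|\le\frac14,
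\end{equation}
with elementary vectors $\Psi_j,\Psi'_j$. Moreover, for every $f\in\ell^2(X)$
\begin{equation}\label{e:detect}
\|f-\Pi_Bf\|\le\frac43\,\|f-Mf\|.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{l:orbits},
\[
\Pi_{B_i}=\sum_{s_i,s_i'\in\cS}w_i(s_i,s_i')\,|\Phi_{s_i}^{B_i}\rangle\langle\Phi_{s'_i}^{B_i}|,
\]
where $w_i$ is the inverse of the Gram matrix. By \eqref{e:overlap} and the choice of $b(m)$, its entries differ from those of the identity matrix by at most $\eta=Cm^{-2}$.

Substitute these sums into $M_I$. A cell shared by an odd block $B_i$ and an even block $B_{i\pm1}$ contributes the scalar product of $\Phi_{s_i'}$ and $\Phi_{s_{i\pm1}}$ over that cell. This factor also differs from the Kronecker delta of the two labels by at most $\eta$. So each choice of labels gives an operator $|\Psi\rangle\langle\Psi'|$ with elementary $\Psi,\Psi'$, multiplied by $2|I|-1$ factors of these two kinds.

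Regard the $2|I|$ labels as vertices and the factors as edges. This graph is connected, so it is a tree. Replacing every factor by the Kronecker delta produces the first sum in \eqref{e:glue}. Summing over the labels one leaf at a time, we see that the replacement changes the coefficients by a total of at most
\[
|\cS|\left((1+|\cS|\eta)^{2|I|-1}-1\right)\le C/m\le1/4 .
\]
This proves \eqref{e:glue}.

Now let $f'=f-\Pi_Bf$ and $I=\{1,\dots,N\}$. The first sum in \eqref{e:glue} annihilates $f'$, so $\|Mf'\|\le\|f'\|/4$. Since $f-Mf=f'-Mf'$, we obtain \eqref{e:detect}.
\end{proof}

\begin{corollary}\label{c:poincare}
There is $C_1=C_1(G)$ such that for every interval $B$ and every $f\in\ell^2(X)$
\[
\|f-\Pi_Bf\|^2\le C_1|B|\,\cD_B(f).
\]
\end{corollary}

\begin{proof}
Choose $m_0$ such that for $m\ge m_0$ Lemma~\ref{l:glue} applies and $32b(m)\le m$. An orbit of $K_B$, with the edges given by $\Sigma_B$, is a connected graph on at most $|G|^{2|B|}$ vertices. Hence the inequality holds for $|B|<m_0$ with some constant $C_1$.

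For $|B|=m\ge m_0$ we argue by induction. Commuting projections satisfy $1-\prod\Pi_{B_i}\le\sum(1-\Pi_{B_i})$. Applying this to each parity and using \eqref{e:detect}, we get
\[
\|f-\Pi_Bf\|^2\le4\sum_i\|f-\Pi_{B_i}f\|^2\le16C_1b(m)\sum_i\cD_{B_i}(f)\le32C_1b(m)\,\cD_B(f),
\]
because each generator belongs to at most two blocks.
\end{proof}

From now on $b=b(W)$, and the cells, the blocks and the operators $M_I$ refer to the interval $B=\Gamma$. Thus $b$ is comparable to $\log W$.

\subsection{An a priori bound for Lagrangian functions}\label{ss:apriori}

\begin{lemma}\label{l:isotropy}
For every $g\in\Sp$ and all subgroups $F_x\le G$,
\[
\Bigl|gY_0\cap\prod_{x\in\Gamma}F_x^2\Bigr|\le\prod_{x\in\Gamma}|F_x|.
\]
\end{lemma}

\begin{proof}
The set in question is the group
\[
Z(G,(F_x))=\Bigl\{v\in\prod_xF_x^2\;:\;[ge_y,v]=0\text{ for all }y\in\Gamma\Bigr\}.
\]
If $G=\Z/p$, it is an isotropic subspace of the symplectic space $\prod_xF_x^2$, and the bound follows. Otherwise choose a subgroup $0\ne G'\ne G$, and let $\overline F_x$ be the image of $F_x$ in $G/G'$. Reduction modulo $G'$ maps $Z(G,(F_x))$ into $Z(G/G',(\overline F_x))$, with kernel $Z(G',(F_x\cap G'))$. Since $|F_x|=|\overline F_x|\,|F_x\cap G'|$, induction on $|G|$ completes the proof.
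\end{proof}

\begin{lemma}\label{l:apriori}
If $f$ is Lagrangian and $I$ omits at most $n$ of the indices $1,\dots,N$, then
\[
\|M_If\|\le e^{Cb(n+1)} .
\]
\end{lemma}

\begin{proof}
The set $I$ splits into at most $n+1$ maximal runs of consecutive indices, and different runs cover disjoint sets of sites. At most $n+1$ cells are left uncovered, so the number $\ell$ of uncovered sites is at most $2b(n+1)$.

Apply \eqref{e:glue} to each run. On the uncovered sites, write the identity as the sum of the $|G|^{2\ell}$ projections onto delta functions. This represents $M_I$ as a combination of operators $|\Psi\rangle\langle\Psi'|$ whose coefficients have absolute values summing to at most $(|\cS|+1)^{n+1}|G|^{2\ell}$. Here $\Psi$ and $\Psi'$ are unit vectors, elementary on the covered sites and delta functions on the others.

Use Lemma~\ref{l:isotropy}, taking for $F_x$ the subgroup in the label of $\Psi'$ at each covered site, and $F_x=G$ at the others. It gives $|\langle\Psi',\Ind_{gY_0}\rangle|\le|G|^{\ell}$. Therefore $\|M_If\|\le(|\cS|+1)^{n+1}|G|^{3\ell}$.
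\end{proof}

\subsection{Loss of energy at defects}\label{ss:loss}

An average of unitaries can nearly preserve the norm only of a nearly invariant vector. We need the following quantitative form of this fact.

\begin{lemma}\label{l:variance}
Let $D_j=\E\,\tau_j^{\xi_j}$ for $1\le j\le n$, where the $\tau_j$ are transvections and the $\xi_j$ are $(\cP,\alpha)$-balanced. Then for every $f\in\ell^2(X)$ and every $j$
\[
\|\tau_jf-f\|^2\le\frac{Cn}{\alpha}\left(\|f\|^2-\|D_n\cdots D_1f\|^2\right).
\]
\end{lemma}

\begin{proof}
First consider one factor $D=\E\,\tau^\xi$, and let $\xi'$ be an independent copy of $\xi$. On $X$ we have $\tau^a=1$. If $\zeta\ne1$ is an eigenvalue of $\tau$, then its order is divisible by some $p\in\cP$. With probability at least $\alpha$ we have $\xi\not\equiv\xi'\bmod p$, and in that case $|\zeta^\xi-\zeta^{\xi'}|\ge4/a$. So, if $f^\perp$ denotes the component of $f$ orthogonal to the $\tau$-invariant functions,
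\[
\|f\|^2-\|Df\|^2=\frac12\,\E\|\tau^\xi f-\tau^{\xi'}f\|^2\ge\frac{8\alpha}{a^2}\|f^\perp\|^2 .
\]
Both $\|\tau f-f\|$ and $\|Df-f\|$ are at most $2\|f^\perp\|$.

Now put $f_j=D_j\cdots D_1f$ and $\delta_j^2=\|f_{j-1}\|^2-\|f_j\|^2$. Then
\[
\|\tau_jf-f\|\le\|\tau_jf_{j-1}-f_{j-1}\|+2\|f_{j-1}-f\|\le C\alpha^{-1/2}\sum_{i \le j}\delta_i,
\]
and the Cauchy--Schwarz inequality gives the claim.
\end{proof}

For $B\subset\Gamma$ let $B^+$ be the union of $B$ and its neighbours in $\Gamma$. The operator
\[
T_B=\prod_{x\in B}D_{3,x}\prod_{x\in B^+}D_{2,x}\prod_{x\in B^+}D_{1,x}
\]
acts only on the sites of $B^+$.

\begin{lemma}\label{l:local}
\begin{enumerate}
\item[\textbf{(I)}] If the sets $B^+$, $B\in\mathcal F$, are pairwise disjoint, then $\|Tf\|\le\|\prod_{B\in\mathcal F}T_Bf\|$ for every $f$.
\item[\textbf{(II)}] There is $\kappa=c\alpha b^{-3}\in(0,1)$ such that $T_B^*T_B\le1-\kappa(1-\Pi_B)$ for every block $B$.
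\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{(I)} Let $U=\bigcup_{B\in\mathcal F}B$. For $x\notin U^+$ the operators $D_{1,x}$ and $D_{2,x}$ commute with everything that acts on $U^+$. Hence
\[
T=\prod_{x\notin U}D_{3,x}\prod_{x\notin U^+}D_{2,x}\prod_{x\notin U^+}D_{1,x}\prod_{B\in\mathcal F}T_B,
\]
and the first three products are contractions.

\textbf{(II)} By Lemma~\ref{l:star}, every element of $\Sigma_B$ is a word in the transvections that occur in $T_B$. Its length is bounded in terms of $\Delta$, because up to renaming the sites there are at most $\Delta$ possibilities for $h_x$. Both $|\Sigma_B|$ and the number of factors in $T_B$ are at most $Cb$. So Corollary~\ref{c:poincare} and Lemma~\ref{l:variance} give
\[
\|f-\Pi_Bf\|^2\le Cb\,\cD_B(f)\le\frac{Cb^3}{\alpha}\left(\|f\|^2-\|T_Bf\|^2\right).\qedhere
\]
\end{proof}

Each set $B_i^+$ meets at most $Cb$ of the others. We can therefore split the indices $1,\dots,N$ into classes $I_1,\dots,I_R$, with $R\le Cb$, so that within a class the indices have the same parity and the sets $B_i^+$ are disjoint. We list the even classes first. The number of defects in the class $I_j$ is measured by the operator
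\[
\cN_j=\sum_{i\in I_j}(1-\Pi_{B_i}).
\]
For an integer $k\ge0$ let $P_{j,k}$ be the spectral projection of $\cN_j$ for the interval $[0,k]$, and put $P_k=P_{R,k}\cdots P_{1,k}$. Note that $P_0=M$.

Inequalities between non-negative operators on different tensor factors can be multiplied. Thus Lemma~\ref{l:local} yields
\begin{equation}\label{e:defects}
T^*T\le(1-\kappa)^{\cN_j}\le P_{j,k}+(1-\kappa)^{k+1}(1-P_{j,k}).
\end{equation}

\begin{lemma}\label{l:two}
For every $f\in\ell^2(X)$ and every $k\ge0$,
\begin{align}
\|Tf\|&\le Re^{-\kappa k/2}\|f\|+\|P_kf\|,\label{e:strong}\\
\|f\|^2-\|Tf\|^2&\ge R^{-2}\left(1-(1-\kappa)^{k+1}\right)\|f-P_kf\|^2.\label{e:weak}
\end{align}
\end{lemma}

\begin{proof}
We use two telescoping identities:
\[
1-P_k=\sum_j(1-P_{j,k})P_{j-1,k}\cdots P_{1,k}=\sum_jP_{R,k}\cdots P_{j+1,k}(1-P_{j,k}).
\]
By \eqref{e:defects} we have $\|T(1-P_{j,k})\|\le e^{-\kappa k/2}$, so the first identity gives \eqref{e:strong}. By the second one, $\|(1-P_{j,k})f\|\ge\|f-P_kf\|/R$ for some $j$. Applying \eqref{e:defects} with this $j$ gives \eqref{e:weak}.
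\end{proof}

\subsection{Contraction of the logarithm of the energy}\label{ss:contr}

\begin{proposition}\label{p:contr}
If $f$ is Lagrangian and $\log\En(f)\ge Cb^2$, then
\[
\log\En(Tf)\le\left(1-c\alpha b^{-8}\right)\log\En(f).
\]
\end{proposition}

\begin{proof}
Let $k\ge1$. We have
\[
P_{j,k}=\sum_{S\subset I_j,\;|S|\le k}\;\prod_{i\in S}(1-\Pi_{B_i})\prod_{i\in I_j\setminus S}\Pi_{B_i}.
\]
Opening the brackets gives at most $(2W)^k$ signed products of projections, each omitting at most $k$ indices of $I_j$. The even classes act first, so $P_k$ is a signed sum of at most $(2W)^{kR}$ operators $M_I$, each omitting at most $kR$ indices. Lemma~\ref{l:apriori} then provides a constant $C_2\ge1$ such that
\[
\|P_kf\|\le(2W)^{kR}e^{Cb(kR+1)}\le e^{C_2b^2k}.
\]

Choose $k=\lfloor\log\|f\|/(3C_2b^2)\rfloor$, which is at least $1$ by assumption. Then
\begin{equation}\label{e:small}
\|P_kf\|\le e^{-2k}\|f\|\le\tfrac12e^{-\kappa k/4}\|f\|.
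\end{equation}
If $\kappa k\ge4\log(2R)$, then \eqref{e:strong} and \eqref{e:small} give $\|Tf\|\le e^{-\kappa k/4}\|f\|$. Otherwise
\[
1-(1-\kappa)^{k+1}\ge\frac{\kappa k}{1+\kappa k}\ge\frac{c\kappa k}{R},
\]
and \eqref{e:weak} and \eqref{e:small} give $\|Tf\|^2\le(1-c\kappa kR^{-3})\|f\|^2$. In both cases
\[
\log\En(f)-\log\En(Tf)\ge c\kappa kR^{-3}\ge c\alpha b^{-8}\log\En(f).\qedhere
\]
\end{proof}

\subsection{The spectral gap}\label{ss:gap}

Write $\Phi_s=\Phi_s^\Gamma$, and let $\Pi_*$ be the orthogonal projection onto the span of the vectors $\Phi_s$, $s\in\cS_0$. These vectors are $\Sp$-invariant, so $g\Pi_*=\Pi_*g=\Pi_*$ for all $g\in\Sp$. The vertex of odd degree is needed only in the next proof, where it breaks the conservation law modulo $2$.

\begin{proposition}\label{p:gap}
If $\Pi_*f=0$, then $\En(Tf)\le(1-c\alpha b^{-5})\,\En(f)$.
\end{proposition}

\begin{proof}
Put $\delta=R\kappa^{-1/2}(\|f\|^2-\|Tf\|^2)^{1/2}$. It is enough to show that $\|f\|\le C\delta$. Let $\bar f=\Pi_\Gamma f=\sum_{s\in\cS}c_s\Phi_s$. Inequality \eqref{e:weak} with $k=0$, combined with \eqref{e:detect}, gives
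\begin{equation}\label{e:close}
\|f-\bar f\|\le\tfrac43\delta .
\end{equation}

Let $z$ be a vertex of odd degree, and let $\tau=\tau_{h_z}$. By part \textbf{(I)} of Lemma~\ref{l:local} we have $\|Tf\|\le\|T_{\{z\}}f\|$, so Lemma~\ref{l:variance} gives $\|\tau f-f\|\le C\delta$. By \eqref{e:close}, also $\|\tau\bar f-\bar f\|\le C\delta$.

On the other hand, $Q(h_z)=1+\deg z=0$ in $\Z/2$. For $s=(F,\chi,\eps)$, formula \eqref{e:Q} shows that $\tau$ multiplies $\Phi_s$ by the character $v\mapsto(-1)^{\eps([h_z,v])}$ of $(F^2)^\Gamma$. This character is non-trivial exactly when $\eps\ne0$. Hence $\tau\Phi_s-\Phi_s$ vanishes for $s\in\cS_0$ and has squared norm $2$ otherwise.

Outside $z$ and its neighbours, $\tau\Phi_s-\Phi_s$ is still a tensor power of $\phi_s$. So for different $s$ these vectors have scalar products of absolute value at most $2\theta^{W-\Delta-1}$. For $W\ge C$ it follows that
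\[
\sum_{s\notin\cS_0}|c_s|^2\le\|\tau\bar f-\bar f\|^2\le C\delta^2.
\]
Finally, $\Pi_*\bar f=0$, and therefore $\|\bar f\|\le\|\sum_{s\notin\cS_0}c_s\Phi_s\|\le C\delta$. Together with \eqref{e:close} this gives $\|f\|\le C\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{t:moments}}\label{ss:final}

The energy $\En(\rho_t)$ does not increase with $t$, and $\log\En(\rho_0)=W\log|G|$. The function $J\rho_t$ is Lagrangian, so Proposition~\ref{p:contr} applies in \eqref{e:three}. Iterating it, we find a time $t_1\le C\alpha^{-1}b^9$ with $\log\En(\rho_{t_1})\le Cb^2$.

From that time on we apply Proposition~\ref{p:gap} to the functions $J(1-\Pi_*)\rho_t$. Note that $\Pi_*\rho_t=\Pi_*\Ind_{Y_0}$ for all $t$. If the constant in the \textbf{size} assumption is large enough, we obtain
\begin{equation}\label{e:mix}
\|\rho_t-\Pi_*\Ind_{Y_0}\|\le\exp(-c\alpha Lb^{-5})\qquad\text{for }L/3\le t\le L.
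\end{equation}

Take $t=\lfloor L/2\rfloor$, and put $\tilde\rho=\E\,\Ind_{g_{t+1}^{-1}\cdots g_L^{-1}Y_1}$. The swap $\iota(q,r)=(r,q)$ satisfies $g_j^{-1}=\iota g_j\iota$ and $\iota Y_0=Y_1$. It permutes the vectors $\Phi_s$, $s\in\cS_0$, so it commutes with $\Pi_*$. Applying \eqref{e:mix} to the layers in reverse order therefore gives the same bound for $\|\tilde\rho-\Pi_*\Ind_{Y_1}\|$.

Both errors are orthogonal to the range of $\Pi_*$. By \eqref{e:hom} and the independence of the two halves,
\[
\E\,\#\Hom(\cok H,G)=\langle\tilde\rho,\rho_t\rangle=\langle\Ind_{Y_1},\Pi_*\Ind_{Y_0}\rangle+O\left(\exp(-c\alpha Lb^{-5})\right).
\]
For $s\in\cS_0$ we have $\langle\Phi_s,\Ind_{Y_0}\rangle=\langle\Phi_s,\Ind_{Y_1}\rangle=1$. So the main term is the sum of the entries of the inverse Gram matrix of $(\Phi_s)_{s\in\cS_0}$. By \eqref{e:overlap} it equals
\[
|\cS_0|+O(\theta^W)=\sum_{F\le G}|\wedge^2F|+O(\theta^W).
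\]
The same estimate holds for every subgroup of $G$ in place of $G$. Since
\[
\#\Hom(\cok H,G)=\sum_{F\le G}\#\Sur(\cok H,F),
\]
induction on $|G|$ gives \eqref{e:moments}. \qed

\appendix
\section{Technical lemmata}\label{appendix}

The group $\SL(2,\Z)$ acts transitively on primitive vectors. By \eqref{e:conj}, a group that contains $\SL(2,\Z)$ at each site of $S$, and contains $\tau_u$ for one vector $u$ that is full on $S$, therefore contains $\tau_u$ for all such vectors. In that case we call the set $S$ \emph{available}. Also by \eqref{e:conj},
\begin{equation}\label{e:sum}
\tau_u\tau_{u'}\tau_u^{-1}=\tau_{u+u'}\qquad\text{whenever }[u,u']=1.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{l:star}]
The set $S$ is available. Apply \eqref{e:sum} to the vectors
\[
\sum_{w\in S}e_w\qquad\text{and}\qquad e'_x+e'_y-e'_z-\sum_{w\in S\setminus\{x,y,z\}}e_w .
\]
Both are full on $S$, their pairing is $1$, and their sum is full on $\{x,y,z\}$.
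\end{proof}

For the whole symplectic group, the analogue of Lemma~\ref{l:orbits} is the classification of abelian covers of a surface by their class in $H_2(F)=\wedge^2F$ (see \cite{E, DT}). We include the short argument, together with the changes needed for $K_B$.

\begin{proof}[Proof of Lemma~\ref{l:orbits}]
The vectors $\Phi_s^B$ are invariant, and by \eqref{e:overlap} they are linearly independent for large $|B|$. The dimension of the space of invariant functions is the number of orbits. The subgroup $F$ generated by the coordinates of $v\in(G^2)^B$ is constant along an orbit. It is therefore enough to show that a given $F$ occurs for at most $|\wedge^2F|\,|F/2F|$ orbits, since this is the number of pairs $(\chi,\eps)$.

Write $F$ as a direct sum of cyclic groups with generators $\gamma_1,\dots,\gamma_n$ of orders $a_1,\dots,a_n$, where $a_{j+1}\mid a_j$. Then $|\wedge^2F|=\prod_{i<j}a_j$. Rename the sites of $B$ as $1,2,\dots$ in their order.

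\emph{Step 1: every triple in $B$ is available in $K_B$.} Suppose that $\{x,y,z\}$ and $\{y,z,w\}$ are distinct available triples. Applying \eqref{e:sum} to $e_x+e_y+e_z$ and $-e_y+e'_z+e_w$ shows that $\{x,z,w\}$ is available. By symmetry so is $\{x,y,w\}$.

Now assume that all triples in $\{1,\dots,j\}$ are available. Since $\{j-1,j,j+1\}$ is available, the observation above gives all the triples $\{x,j,j+1\}$ with $x<j$, and then all the triples $\{x,y,j+1\}$ with $x<y<j$. The claim follows by induction on $j$.

\emph{Step 2: an auxiliary site.} If $|B|$ is large, some four sites beyond the first $n+2$ carry the same pair $(q,r)$. Call three of them $x$, $y$ and $o$. Using $\SL(2,\Z)$, change the pairs at $x$ and $y$ to $(-q,-r)$ and $(r,-q)$. Then $\tau_{e'_x+e'_y+e'_o}$ makes $r_o=0$. Thanks to the fourth site, the coordinates on $B'=B\setminus\{o\}$ still generate $F$.

For distinct $i,j\in B'$ the transvection $\tau_{e_i+e_j+e_o}$ preserves the set $\{r_o=0\}$, and on this set it acts on the coordinates in $B'$ as $\tau_{e_i+e_j}$. The transvections $\tau_{e_i+e_j}$ and the single-site groups generate $\Sp(2|B'|,\Z)$. So we may apply any element of that group on $B'$, at the price of changing $q_o$. In particular, we may use the maps
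\[
(q,r)\mapsto(Uq,U^{-\top}r),\qquad(q,r)\mapsto(q+Sr,r),\qquad(q,r)\mapsto(q,r+Sq),
\]
where $U\in\GL(|B'|,\Z)$ and $S$ is a symmetric integer matrix.

\emph{Step 3: a normal form on $B'$.} Subtracting equal entries from each other by maps of the first kind, we make all but $|F|$ entries of $q$ vanish. On the sites where $q$ vanishes we do the same with $r$. Now all but $2|F|$ sites of $B'$ carry the zero pair.

If $r_z=0$, maps of the first two kinds add to $q_z$ any coordinate of another site and change nothing else on $B'$. We can thus write $\gamma_1,\dots,\gamma_n$ into the $q$-coordinates of $n$ empty sites, and permute these sites to the places $1,\dots,n$.

Next we clear the other entries of $q$ by maps of the first kind. Maps of the third kind then clear $r_y$ for $y>n$, and bring the remaining entries to the form
\[
r_i=\sum_{j>i}c_{ij}\gamma_j,\qquad0\le c_{ij}<a_j .
\]
This leaves at most $|\wedge^2F|$ possibilities on $B'$. The site $o$ carries a pair $(\gamma,0)$ with $\gamma\in F$.

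\emph{Step 4: reduction of the auxiliary site.} For $i\le n$ let $u_\pm=e'_i+e_{n+1}\pm e_o$. We have $[u_+,u_-]=0$, and $[u_\pm,v]=-\gamma_i$ for the current vector $v$. Hence $\tau_{u_+}^{-1}\tau_{u_-}$ adds $2\gamma_i$ to $q_o$ and changes nothing else. So we may assume that $\gamma$ lies in a fixed set of representatives of $F/2F$.

It remains to move this pair to a fixed place. The sites $o$, $n+1$, $n+2$ carry $(\gamma,0)$, $0$, $0$. The transvection $\tau_{e'_o+e'_{n+1}+e'_{n+2}}$ turns these into $(\gamma,-\gamma)$, $(0,-\gamma)$, $(0,-\gamma)$, and single-site maps then make all three equal to $(\gamma,0)$. The same configuration is reached from $0$, $(\gamma,0)$, $0$. So the pair $(\gamma,0)$ can be moved to the site $n+1$.

Every orbit thus contains one of $|\wedge^2F|\,|F/2F|$ fixed vectors, as required.
\end{proof}

\end{document}
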